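\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Rat}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Area}{\operatorname{Area}}
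\newcommand{\step}[2]{\medskip\noindent{\bf step #1} #2\par\smallskip}

\title[Finite time bubbling in every degree]{Finite time bubbling in every degree for the energy critical harmonic heat flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the harmonic heat flow from $\RR^2$ into a two-sphere with a smooth metric $g$. For a generic $g$, which can be taken real analytic and arbitrarily close to the round metric, and for every $d\geq1$, we construct a smooth solution which blows up in finite time by concentrating a single harmonic map of degree $d$. The speed is $(T-t)/|\log(T-t)|^2$ in every degree. Degree two already occurs for nearly round ellipsoids of revolution. The bubbles are selected by a finite dimensional variational problem: in this regime they must be critical points of a renormalized second moment of the energy density, and every nondegenerate critical point occurs. For the round metric, the only critical point has degree one.
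\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}

Let $g$ be a smooth metric on $\Sp=\CC\cup\{\infty\}$. By uniformization we may assume that
$$g=fg_0=\rho(\zeta)|d\zeta|^2,\qquad f\in C^\infty(\Sp),\quad f>0,$$
where $g_0$ is the round metric. We denote the area form of $g$ by $\omega$. The gradient flow of $E(u)=\frac12\int|\nabla u|_g^2$ for maps $u:\RR^2=\CC\to(\Sp,g)$ is
\be\label{flow}
\pa_tu=4\left(\pa_z\pa_{\bar z}u+(\pa_\zeta\log\rho)(u)\,\pa_zu\,\pa_{\bar z}u\right).
\ee
By a solution we mean a smooth finite energy solution whose derivatives are bounded on compact time intervals. The Cauchy problem is locally well posed in this class. The equation and the energy are invariant under
\be\label{scaling}
u(t,z)\mapsto u(|k|^2t,kz),\qquad k\in\CC^*.
\ee
The finite energy stationary solutions are the rational functions of $z$ or of $\bar z$, and those of degree $d$ have energy $d\Area(g)$.

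Struwe \cite{Struwe} proved that the flow stays smooth wherever the energy on discs of a fixed radius stays small. In particular a local bound on $\|\nabla u(t)\|_{L^4}$ implies interior bounds on all derivatives. At a singularity, the lost energy is carried by finitely many rescaled harmonic maps, the bubbles, see Ding and Tian \cite{DT}, Qing and Tian \cite{QT}, and the recent works \cite{JLS}, \cite{RWW}. This theory allows any harmonic sphere as a bubble, and leaves the following question open: {\it which harmonic spheres can the flow actually concentrate in finite time?}

\subsection{The degree of the bubble}

The first singularities were found by Chang, Ding and Ye \cite{CDY} in the $1$-corotational class. Van den Berg, Hulshof and King \cite{BHK} predicted that their generic scale is a constant multiple of
\be\label{law}
\la(t)=\frac{T-t}{|\log(T-t)|^2}.
\ee
Rapha\"el and Schweyer \cite{RS1} constructed this regime for all surfaces of revolution and proved its corotational stability. They obtained the excited regimes in \cite{RS2}. D\'avila, del Pino and Wei \cite{DPW} removed the symmetry assumption for the round sphere. In all these works the bubble has degree one.

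In higher degree the available results go in the opposite direction. For the round sphere, $k$-corotational solutions with $k\geq2$ do not blow up in finite time. After \cite{GGT}, \cite{GNT}, this was proved at all energies by Kim and Merle \cite{KM} for $k\geq3$, by Jeong and Kim \cite{JK} for $k=2$, and by Samuelian \cite{Sam} on the disc. For $k=1$, a singularity carries exactly one bubble \cite{Kim}. Evidence of this kind is the basis of the expectation, stated in the introduction of \cite{DPW} for the round sphere, that higher degree blow up is absent. To our knowledge, no finite time bubble of degree $d\geq2$ was known for any metric on $\Sp$.

\subsection{Statement of the results}

We show that for a typical target every degree occurs. Differences of maps in the next statement are taken in $\RR^3\supset\Sp$.

\begin{theorem}[Blow up in every degree]\label{thmmain}
There is a residual subset $\mathcal G$ of $\{f\in C^\infty(\Sp):f>0\}$, containing real analytic functions arbitrarily close to $1$, with the following property. For all $f\in\mathcal G$ and $d\geq1$, there exist a rational map $Q$ of degree $d$ and a solution $u$ of \eqref{flow} on a finite interval $[0,T)$ such that:

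\noindent{\em (i) Single bubble and sharp speed:} with $\la(t)$ given by \eqref{law}, and for some map $u^*$,
\be\label{conv}
\lim_{t\to T}\left\|u(t,z)-Q\Big(\frac z{\la(t)}\Big)-\big(u^*(z)-Q(\infty)\big)\right\|_{\dot H^1\cap L^\infty}=0.
\ee
{\em (ii) Regularity of the body map:} $\nabla u^*\in L^2\cap L^4$ and $u^*(0)=Q(\infty)$.

\noindent{\em (iii) Almost minimal energy:} $u$ can be chosen with $E(u(0))$ arbitrarily close to $d\Area(g)$.
\end{theorem}

We now describe the admissible $Q$. Up to a rotation of $\Sp$, we may assume $Q(\infty)=0$. Let
$$\Rat_d=\{Q=R/P:\ P\mbox{ monic of degree }d,\ \deg R\leq d-1,\ P,R\mbox{ coprime}\}.$$
This is an open subset of $\CC^{2d}$. Its tangent space $T_Q$ consists of the holomorphic sections $V$ of $Q^*T\Sp$ which vanish at $y=\infty$. We set
$$m(Q)=\lim_{y\to\infty}yQ(y),\qquad m(V)=\lim_{y\to\infty}yV(y),\qquad \Lambda Q=yQ'\in T_Q,$$
$$T^0_Q=\{V\in T_Q:\ m(V)=0\},\qquad (V_1,V_2)=\int_\CC\rho(Q)V_1\overline{V_2}\,dy .$$
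The hyperplane $T_Q^0$ is the set of square integrable elements of $T_Q$, and the pairing converges as soon as one factor is in $T^0_Q$. We say that $Q$ is {\it balanced} if
\be\label{balanced}
(\Lambda Q,V)=0\quad\mbox{for all }V\in T^0_Q .
\ee
Since $m(\Lambda Q)=-m(Q)$, this forces $m(Q)\neq0$. After a complex dilation, a balanced map thus belongs to $\Sigma_d=\{Q\in\Rat_d:m(Q)=1\}$. We will see that the balanced maps of $\Sigma_d$ are the critical points on $\Sigma_d$ of
\be\label{defK}
K(Q)=\int_{\Sp}\Big(\sum_{Q(y)=\zeta}|y|^2-\frac1{|\zeta|^2}\Big)\,\omega(\zeta).
\ee
We let $\kappa_d=\inf_{\Sigma_d}K$ and $\kappa_0=+\infty$.

\begin{theorem}[Selection of the bubble]\label{thmselect}
Let $g=fg_0$ be any smooth metric and let $d\geq1$.

\noindent{\em (i) Nondegenerate critical points:} for every nondegenerate critical point $Q\in\Sigma_d$ of $K$, there is a solution satisfying the conclusions of Theorem \ref{thmmain}.

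\noindent{\em (ii) Minimizers:} if $\kappa_d<\kappa_{d-1}$, the same conclusions hold with $Q$ replaced by a family $Q_t$ which stays in a compact subset of $\Rat_d$.

\noindent{\em (iii) Necessity:} for every $Q\in\Rat_d$ there is $\delta_1>0$ with the following property. Let $u$ be a solution on $[0,T)$ such that $\pa_{\bar z}u$ is bounded, $u(t,\la(t)\cdot)\to Q$ locally uniformly as $t\to T$, and $\sup_z\dist(u(t,z),Q(z/\la(t)))\leq\delta_1$ for $t$ near $T$. Then $Q$ is balanced.
\end{theorem}

{\it Comments on the results:}

\smallskip
{\it 1. Surfaces of revolution.} Lemma \ref{examples} shows that $\kappa_2<\kappa_1$ at an equatorial point of any non round ellipsoid of revolution close to the round sphere. Degree two bubbles therefore occur for the targets considered in \cite{RS1}. The same lemma shows that at a pole of a surface of revolution, and so at any point of the round sphere, all balanced maps have degree one. This is why the phenomenon is invisible in corotational symmetry, and why the regime we construct requires an assumption on $g$.

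\smallskip
{\it 2. The mechanism.} The resonance of the linearized operator, which is responsible for \eqref{law} in \cite{RS1}, exists in every degree. It is the line of $T_Q$ orthogonal to $T_Q^0$. We show that the radiation pushes the bubble along this line, so that the bubble shrinks without changing its shape exactly when \eqref{balanced} holds. Balanced maps of high degree exist because, for generic $g$, inserting a small bubble at the center of a minimizer of $K$ lowers $K$ at first order.

\smallskip
{\it 3. The method.} We use no approximate solution. We estimate $w=\pa_{\bar z}u$, which solves a linear covariant heat equation, and recover $u$ from $w$ by elliptic theory. This unknown comes from the Bogomol'nyi factorization. It was used for the heat flow by Topping \cite{Top}, in \cite{GGT}, \cite{GNT}, and by Song and Waldron \cite{SW} and He, Li and Song \cite{HLS}, who bound the scale of almost holomorphic singularities from above. The $L^2$ geometry of $\Rat_d$, with its non normalizable directions and its K\"ahler potential, of which $K$ is a version, goes back to Ward \cite{Ward} and Ruback \cite{Ruback}. Unstable directions are handled by a shooting argument of Wa\.zewski type, as in \cite{MZ}, \cite{RS2}.

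\smallskip
{\it 4. What is not proved.} We make no stability claim for these solutions, and we expect their codimension to grow with $d$. Theorem \ref{thmselect}(iii) concerns only the speed \eqref{law}. We do not classify faster singularities or bubble trees.

\medskip
{\bf Notations:} We fix a smooth radial nonincreasing cut off $\chi$, equal to $1$ for $|y|\leq1$ and to $0$ for $|y|\geq2$, and let $\chi_M=\chi(\cdot/M)$ and $\jy=1+|y|$. Integrals over $\CC$ are with respect to Lebesgue measure. We view $T\Sp$ as a holomorphic line bundle with Hermitian product $\langle v_1,v_2\rangle=\rho v_1\bar v_2$. We write $D$ for the Levi-Civita connection pulled back by the map under consideration, and $D_z=\frac12(D_1-iD_2)$, $D_{\bar z}=\frac12(D_1+iD_2)$.

\section{Construction of the blow up profiles}

This section is finite dimensional. We study $K$ and show that, for generic $f$, it has a nondegenerate minimizer in every degree.

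\subsection{The renormalized second moment}

Let $\overline\Sigma_d\simeq\CC^{2d-1}$ be the set of all pairs $(P,R)$ of monic polynomials of degrees $d$ and $d-1$, coprime or not. Let $y_1(\zeta),\dots,y_d(\zeta)$ be the roots of $P-R/\zeta$, and $S=\sum_j|y_j|^2$. We extend $K$ to $\overline\Sigma_d$ by $K=\int(S-|\zeta|^{-2})\omega$. This expression is linear in $f$, and we write $K_f$ when needed.

\begin{lemma}[Structure of $K$]\label{lemmaK}
{\em (i)} $K$ is continuous on $\overline\Sigma_d$ and tends to $+\infty$ at infinity, locally uniformly with respect to $f>0$ in $C^0$. Moreover $K\geq\kappa_{d-1}$ on $\overline\Sigma_d\setminus\Sigma_d$. In particular $\{K\leq\kappa\}$ is a compact subset of $\Sigma_d$ for all $\kappa<\kappa_{d-1}$.

\noindent{\em (ii)} $K$ is smooth on $\Sigma_d$, its derivatives of order $k$ are locally bounded by $C\|f\|_{C^{k+1}}$, and
\be\label{dK}
dK_Q(V)=-2\re(V,\Lambda Q)\quad\mbox{for }V\in T^0_Q.
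\ee
\end{lemma}

\begin{proof}
\step{1}{Continuity and growth.}
Let $\tau=1/\zeta$ and write $P-\tau R=y^d+\sum_{k=1}^d(p_k-\tau r_{k-1})y^{d-k}$, where $r_0=1$. As $\tau\to\infty$, $d-1$ roots converge to those of $R$, and the sum of all roots is $\tau-p_1$. Hence $|S-|\tau|^2|\lesssim1+|\tau|$ on compact subsets of $\overline\Sigma_d$. Since $\omega\simeq(1+|\tau|)^{-4}d\tau$, $K$ is well defined and continuous.

Let $N=\int_{|\tau|\leq1}S\,d\tau$. From $|p_k-\tau r_{k-1}|^{2/k}\lesssim S$ we get $|p_k|+|r_{k-1}|\lesssim N^{k/2}$. Thus $N\gtrsim1$, and $N\to\infty$ at infinity in $\overline\Sigma_d$. With the convention $p_2=r_1=0$ if $d=1$,
$$S\geq\Big|\sum_jy_j^2\Big|=\left|\tau^2+2(r_1-p_1)\tau+p_1^2-2p_2\right|\geq|\tau|^2-CN|\tau|\quad\mbox{for }|\tau|\geq1.$$
Splitting the integral at $|\tau|=M$ gives $K\geq cN-CM^2-CN/M$, and we choose $M$ large. Finally, cancelling a common root $y_0$ of $P$ and $R$ produces an element of $\overline\Sigma_{d-1}$ and lowers $K$ by $\Area(g)|y_0|^2\geq0$.

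\step{2}{First variation.}
For $Q\in\Sigma_d$ let $e_Q=\rho(Q)|Q'|^2$. For small $\delta$, the set $\{|Q|>\delta\}$ differs from the disc $\{|y|<1/\delta\}$ by shrinking neighborhoods of the zeros of $Q$, and by part of an annulus of bounded width. Changing variables in \eqref{defK} and letting $\delta\to0$, we obtain
$$K(Q)=\int_\CC|y|^2(e_Q-e_{1/y})\,dy .$$
The function $e_Q-e_{1/y}$ and its derivatives along $\Sigma_d$ are $O(\jy^{-5})$, which gives the regularity of $K$. The variation of $e_Q$ in the direction $V$ is $2\re\pa_y\langle V,Q'\rangle$. Since $\langle V,Q'\rangle=O(\jy^{-4})$, an integration by parts yields \eqref{dK}.
\end{proof}

\subsection{Raising the degree}

Let $\hat T_Q$ be the space of meromorphic sections of $Q^*T\Sp$ which are $O(y^{-2})$ at infinity and whose only possible pole is a simple one at $y=0$. It contains $T_Q^0$ as a complex hyperplane.

\begin{lemma}[Insertion of a bubble]\label{insert}
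Assume that $Q\in\Sigma_d$ minimizes $K$, and that $(V,\Lambda Q)\neq0$ for some $V\in\hat T_Q$. Then $\kappa_{d+1}<\kappa_d$.
\end{lemma}

\begin{proof}
Choose $(v_1,v_2)\in\CC^2$ not parallel to $(P(0),R(0))$, and let
$$(P_\delta,R_\delta)=(yP+\delta v_1,\ yR+\delta v_2)\in\overline\Sigma_{d+1},\qquad\delta\geq0.$$
Then $K(P_0,R_0)=\kappa_d$. For small $\delta>0$ the pair is coprime, and $|P_\delta|+|R_\delta|\gtrsim|y|+\delta$ for $|y|\leq1$. Thus $Q_\delta=R_\delta/P_\delta$ satisfies, for $|y|\leq1$,
$$|\pa_\delta Q_\delta|_g\lesssim\frac1{|y|+\delta},\qquad|Q_\delta'|_g\lesssim\frac{|y|^2+\delta}{(|y|+\delta)^2}.$$
Hence $|\langle\pa_\delta Q_\delta,\Lambda Q_\delta\rangle|\lesssim|y|^{-1}\jy^{-2}$ on $\CC$. By \eqref{dK} and dominated convergence,
$$\lim_{\delta\to0}\frac d{d\delta}K(Q_\delta)=-2\re(V_*,\Lambda Q),\qquad V_*=\frac{v_2P-v_1R}{yP^2}\in\hat T_Q\setminus T_Q^0 .$$
The linear form $(\cdot,\Lambda Q)$ vanishes on $T^0_Q$ but not on $\hat T_Q$, so $(V_*,\Lambda Q)\neq0$. Multiplying $(v_1,v_2)$ by a phase makes the limit negative.
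\end{proof}

\begin{lemma}[Surfaces of revolution]\label{examples}
{\em (i)} Let $g$ be the metric of the ellipsoid $(1+\delta)^{-2}x_1^2+x_2^2+x_3^2=1$, with $\zeta=0$ at the point $(0,0,1)$. If $\delta\neq0$ is small, then $\kappa_2<\kappa_1$.

\noindent{\em (ii)} If $\rho$ is radial, the only balanced map in $\bigcup_d\Sigma_d$ is $1/y$.
\end{lemma}

\begin{proof}
(i) The ellipsoid is the radial graph of $r=1+\delta x_1^2+O(\delta^2)$, with metric $r^2g_0+dr^2$. If $\theta$ is the angle from the $x_1$ axis, then $r_\theta=O(\delta\sin\theta)$, so the Mercator coordinates of $g$ and $g_0$ differ uniformly by $O(\delta^2)$. Hence $g$ is isometric to $fg_0$, where $f=1+2\delta x_1^2+O(\delta^2)$ is even in each variable. By symmetry $K(1/(y-p))=\Area(g)|p|^2$, so the minimizer in degree one is $Q=1/y$. For $V=Q'/y\in\hat T_Q$,
$$(V,\Lambda Q)=\int_{\Sp}e^{2i\arg\zeta}\,\omega=\frac{4\pi}3\delta+O(\delta^2)\neq0,$$
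and Lemma \ref{insert} applies.

(ii) Let $Q\in\Sigma_d$ be balanced. The section $V=yQ'+Q$ belongs to $T_Q^0$. The function $F=\sum_j|\zeta y_j(\zeta)|^2$ is subharmonic on $\CC$, and a change of variables gives
$$0=2\re(V,\Lambda Q)=\int\frac1{|\zeta|}\frac{\pa F}{\pa|\zeta|}\,\omega .$$
The circular means of $F$ are nondecreasing, hence they are constant. So $F$ is harmonic and each $\zeta y_j$ is locally constant. For the branch $y_1\sim1/\zeta$ this means $y_1=1/\zeta$, that is $Q=1/y$.
\end{proof}

\subsection{Generic metrics}

Let $\mathcal E$ be the Hilbert space of real functions on $\Sp$ whose spherical harmonic components satisfy $\sum_le^{l^2}\|\phi_l\|_{L^2}^2<\infty$. Its elements are real analytic. It embeds continuously in $C^\infty$ and is dense in $C^0$. By Lemma \ref{lemmaK} there is a smooth map $\Phi:\Sigma_d\to\mathcal E$ such that
$$K_\phi(Q)=\langle\Phi(Q),\phi\rangle_{\mathcal E}\quad\mbox{for all }\phi\in\mathcal E.$$
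We write $(\cdot,\cdot)_\phi$ for the pairing of sections with $f$ replaced by $\phi$.

\begin{lemma}[Transversality]\label{transverse}
$\Phi$ is an injective immersion. For each $Q\in\Sigma_d$ there is $\phi\in\mathcal E$ such that $\re(\cdot,\Lambda Q)_\phi$ vanishes on $T^0_Q$ but not on $\hat T_Q$.
\end{lemma}

\begin{proof}
We work on a small sector $\Omega$ with vertex $\zeta=0$ which contains no critical value. The roots $y_j$ are holomorphic on $\Omega$. As $\zeta\to0$, we have $\zeta y_1\to1$ and the other roots stay bounded. We use polarization: a holomorphic function of $(\zeta,\bar\zeta')$ which vanishes for $\zeta'=\zeta$ vanishes identically.

If $\Phi(Q)=\Phi(\tilde Q)$, then $S=\tilde S$, and so $\sum_jy_j(\zeta)\overline{y_j(\zeta')}=\sum_j\tilde y_j(\zeta)\overline{\tilde y_j(\zeta')}$. We multiply by $\bar\zeta'$ and let $\zeta'\to0$. This gives $y_1=\tilde y_1$, hence $Q=\tilde Q$.

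For $V\in\hat T_Q$, let $Y_j=(V/Q')(y_j)$, so that $(V,\Lambda Q)=\int\sum_jY_j\bar y_j\,\omega$. Let $\mathcal Z$ be the real vector space of those $V\in\hat T_Q$ such that $\re(V,\Lambda Q)_\phi=0$ for all $\phi\in\mathcal E$. For $V\in\mathcal Z$, polarization gives
\be\label{polar}
\sum_j\left(Y_j(\zeta)\overline{y_j(\zeta')}+y_j(\zeta)\overline{Y_j(\zeta')}\right)=0 .
\ee
Let $J$ be the set of indices $j$ such that $y_j\to0$ as $\zeta\to0$. If $J\neq\emptyset$, then $Q$ vanishes to order $|J|$ at $0$, and we let $\alpha$ be the residue of $V$ at $0$. As $\zeta\to0$, the function $\zeta Y_j=(QV/Q')(y_j)$ tends to $\alpha/|J|$ if $j\in J$, and to $0$ otherwise. Multiplying \eqref{polar} by $\bar\zeta'$ and letting $\zeta'\to0$, we find
$$Y_1=0\ \mbox{ if }J=\emptyset,\qquad Y_1=-\frac{\bar\alpha}{|J|}\sum_{j\in J}y_j\ \mbox{ otherwise}.$$
Now $Y_1$ determines $V$. Hence $\mathcal Z\cap T^0_Q=\{0\}$, which by \eqref{dK} says that $\Phi$ is an immersion.

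Moreover $\dim_\RR\mathcal Z\leq1$. Otherwise $J\neq\emptyset$, and $\mathcal Z$ contains sections $V_1,V_i$ with residues $1,i$. The above formula gives $V_i=-iV_1$, which has residue $-i$, a contradiction. Since $T^0_Q$ has real codimension two in $\hat T_Q$, the space $T^0_Q+\mathcal Z$ is a proper subspace of $\hat T_Q$. The forms $\re(\cdot,\Lambda Q)_\phi$, $\phi\in\mathcal E$, are exactly the real linear forms on $\hat T_Q$ which vanish on $\mathcal Z$, and the last claim follows.
\end{proof}

\begin{proposition}[Balanced maps of every degree]\label{generic}
Let $\mathcal G_d$ be the set of smooth $f>0$ such that $K_f$ has a unique minimizer on $\overline\Sigma_d$, which lies in $\Sigma_d$ and is nondegenerate. Then $\mathcal G_d$ is open in $C^\infty$. Every smooth $f>0$ can be moved into $\mathcal G_d$ by an arbitrarily small perturbation in $\mathcal E$.
\end{proposition}

\begin{proof}
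By Lemma \ref{lemmaK}, both $\mathcal G_d$ and $\mathcal A_d=\{f:\kappa_d<\kappa_{d-1}\}$ are open. Since $\mathcal A_1$ contains every $f$, it suffices by induction to move any $f\in\mathcal A_d$ into $\mathcal G_d\cap\mathcal A_{d+1}$.

Fix $\kappa_d<\kappa<\kappa_{d-1}$, and let $\cC=\{K_f\leq\kappa\}$, a compact subset of $\Sigma_d$. For $\tilde f$ close to $f$, all minimizers of $K_{\tilde f}$ lie in the interior of $\cC$. For small $\delta>0$, let $Q_*$ minimize $K_f-\delta\|\Phi\|^2_{\mathcal E}$ on $\cC$, and put $f_1=f-2\delta\Phi(Q_*)$. Expanding the square and using Lemma \ref{transverse}, we get for some $c>0$
\be\label{quadratic}
K_{f_1}(Q)-K_{f_1}(Q_*)\geq\delta\|\Phi(Q)-\Phi(Q_*)\|_{\mathcal E}^2\geq c|Q-Q_*|^2\quad\mbox{on }\cC,
\ee
where $|\cdot|$ is the norm of $\CC^{2d}$. Let $\phi$ be given by Lemma \ref{transverse} at $Q_*$. Then $Q_*$ is a critical point of $K_\phi$, so the quadratic lower bound in \eqref{quadratic} persists for $f_1+t\phi$ when $t$ is small. Hence $f_1+t\phi\in\mathcal G_d$, with the same minimizer $Q_*$. For a suitable $V\in\hat T_{Q_*}$, the number $(V,\Lambda Q_*)_{f_1+t\phi}$ is a nonconstant affine function of $t$. By Lemma \ref{insert}, $f_1+t\phi\in\mathcal A_{d+1}$ for all small $t$, with at most one exception.
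\end{proof}

\section{The trapped regime}

We now show that a solution which stays near a bubble of scale \eqref{law} obeys, up to small errors, an autonomous differential equation on $\Rat_d$.

\subsection{Setting the bootstrap}

Replacing $\zeta$ by $k\zeta$ and $Q(y)$ by $kQ(ky)$, with $k>0$, preserves $\Sigma_d$ and multiplies $K$ by a positive constant. In view of \eqref{scaling}, we may thus assume $\rho(0)=1$. We translate time so that $T=0$, and set
$$\sigma=-t=e^{-s},\quad\la=\frac\sigma{s^2},\quad\mu=\frac\la{\sqrt\sigma},\quad L=|\log\mu|=\frac s2+2\log s,$$
$$x=\frac z{\sqrt\sigma},\qquad y=\frac z\la,\qquad U(s,y)=u(t,z).$$

Let $w=\pa_{\bar z}u$, a section of $u^*T\Sp$. Equation \eqref{flow} reads $\pa_tu=4D_zw$. Since $D_tw=D_{\bar z}\pa_tu$,
\be\label{eqw}
D_tw=4D_{\bar z}D_zw=(D_1^2+D_2^2)w-Bw,
\ee
where $B=i[D_1,D_2]$ is a real function with $|B|\leq C|\nabla u|^2$. In particular
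\be\label{bochner}
(\pa_t-\Delta)|w|^2=-2|Dw|^2-2B|w|^2,
\ee
and the first form of \eqref{eqw} shows that $\|w(t)\|_{L^2}$ is nonincreasing. We fix $\delta_0=\delta_0(g)>0$ so small that, wherever the coordinate of $u$ satisfies $|u|\leq\delta_0$,
\be\label{convex}
(\pa_t-\Delta)|u|^2\leq-|\nabla u|^2,\qquad(\pa_t-\Delta)|w|^2\leq\frac{|\nabla u|^2}{2\delta_0^2}|w|^2 .
\ee

We write $Q_a$ for the element of $\Rat_d$ with coefficients $a\in\CC^{2d}$, and $Q_{a,b}=b+Q_a$ for $b\in\CC$. The derivatives of $Q=Q_{a,b}$ with respect to $(a,b)$ form a basis of the space $H^0(Q)$ of all holomorphic sections of $Q^*T\Sp$ over the Riemann sphere, which has dimension $2d+1$.

Let $\cC\subset\Rat_d$ be compact. We choose a compact neighborhood $\cC'$ of $\cC\times\{0\}$ in $\Rat_d\times\CC$, and $M_0\geq2$, such that $|Q|\leq\delta_0/2$ on $\{|y|\geq M_0\}$ for all $Q\in\cC'$. Let $\delta_1=\delta_1(g,\cC)>0$ be small and let $\Theta\geq1$. Let $\vartheta$ be a smooth radial function of integral one, supported in $\{1\leq|x|\leq2\}$. We say that $u$ is {\it trapped} on an interval $I$ with initial point $s_0$ if, for all $s\in I$:
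\begin{itemize}
\item Proximity to a bubble:
\be\label{T1}
\min_{Q\in\cC}\ \sup_z\ \dist\big(u(t,z),Q(z/\la)\big)\leq\delta_1 .
\ee
In particular $|u|\leq\delta_0$ for $|z|\geq M_0\la$.
\item Bound on the radiation:
\be\label{T2}
\|w\|_{L^2(dz)}+\|w\|_{L^\infty}\leq\Theta .
\ee
\item Bound on the base point:
\be\label{T3}
|\beta|\leq1,\quad\mbox{where}\quad\beta=\sigma^{-1/8}q,\quad q(s)=\int\vartheta(x)u(t,\sqrt\sigma x)\,dx .
\ee
\end{itemize}
In this section $u$ is trapped on $I$. Implicit constants depend only on $(g,\cC,\Theta)$, and $s_0$ is large depending on these.

\subsection{Decomposition of the flow}

If $U$ is uniformly close to a rational map $Q$, we measure their difference by
\be\label{defeta}
\eta=\frac{(U-Q)(1+|Q|^2)}{1+\bar QU}\,\pa_\zeta .
\ee
This formula is equivariant under rotations of $\Sp$, so it defines a smooth section of $Q^*T\Sp$, with $|\eta|\simeq\dist(U,Q)$. By \eqref{T1} and the implicit function theorem, there is a unique $Q=Q_{a,b}\in\cC'$ at distance $O(\delta_1)$ from $U$ such that
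\be\label{ortho}
\int_{|y|\leq1}\langle\eta,V\rangle\,dy=0\quad\mbox{for all }V\in H^0(Q).
\ee
Indeed, the Jacobian at $U=Q$ is minus a Gram matrix. The parameters $(a,b)$ depend smoothly on the restriction of $U$ to the unit disc, and differentiating \eqref{ortho} gives
\be\label{roughmod}
|a_s|\lesssim\|U_s\|_{L^2(|y|\leq1)} .
\ee

\begin{lemma}[Elliptic control of the map]\label{elliptic}
Under \eqref{T1} and \eqref{T2},
\be\label{esteta}
\|D\eta\|_{L^4(dy)}+\|\jy^{-1/2}\eta\|_{L^\infty}\lesssim\la^{1/2},
\ee
\be\label{estgrad}
|\nabla u|\lesssim\frac\la{(\la+|z|)^2}+h\quad\mbox{with}\quad\|h\|_{L^4(dz)}\lesssim1,
\ee
\be\label{estq}
|q-b|+|q_s|\lesssim\sigma^{1/4}.
\ee
\end{lemma}

\begin{proof}
Differentiating \eqref{defeta},
$$\pa_{\bar y}\eta=\frac{(1+|Q|^2)^2\,\pa_{\bar y}U-\overline{Q'}\,(U-Q)^2}{(1+\bar QU)^2},\quad\mbox{so}\quad|\pa_{\bar y}\eta|\lesssim|\pa_{\bar y}U|+\jy^{-2}|\eta|^2 .$$
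By \eqref{T2}, $\|\pa_{\bar y}U\|_{L^4(dy)}=\la^{1/2}\|w\|_{L^4(dz)}\lesssim\la^{1/2}$. The $L^4$ norm of the quadratic term is at most $C\delta_1\|\jy^{-1/2}\eta\|_{L^\infty}$, with $C$ independent of $\Theta$. Lemma \ref{dbar} now gives \eqref{esteta}. Then \eqref{estgrad} follows with $h=\la^{-1}|D\eta|(z/\la)$.

For $1\leq|x|\leq2$, \eqref{esteta} gives $|u-b|\lesssim\sigma^{1/4}$, and hence the bound on $q-b$. At fixed $x$ in this annulus,
$$\pa_su=4\sigma\pa_zw+O(\sigma|\nabla u||w|)-\tfrac12x\cdot\nabla_x(u-b).$$
We multiply by $\vartheta$, and integrate the first and last terms by parts. The three contributions to $q_s$ are $O(\sigma^{1/2})$, $O(\sigma^{3/4})$ and $O(\sigma^{1/4})$.
\end{proof}

Together with \eqref{T3}, this gives $|b|\lesssim\sigma^{1/8}$. Let $\hat\eta$ be defined by \eqref{defeta} with $Q=Q_a$. For every fixed $M$,
\be\label{local}
\|\hat\eta\|_{W^{1,4}(|y|\leq2M)}\leq C(M)\sigma^{1/8}.
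\ee
On such discs we identify $U^*T\Sp$ with $Q_a^*T\Sp$ by parallel transport along short geodesics. In the variable $y$, the two connections then differ by at most $C(M)\sigma^{1/8}$ in $L^4$, and their curvatures by at most $C(M)\sigma^{1/8}$ in $L^2$.

\subsection{Equation for the radiation}

At the parabolic scale, the bubble acts on $w$ as an absorbing disc of radius $\mu$. We now quantify this. In this subsection, derivatives are taken in the variables $(s,x)$. Let $G=(4\pi)^{-1}e^{-|x|^2/4}$. For sections of $u^*T\Sp$ we set
$$(\phi_1,\phi_2)_G=\int\langle\phi_1,\phi_2\rangle G\,dx,\qquad\|\phi\|^2=(\phi,\phi)_G,\qquad\|\phi\|_\cH^2=\int\Big(|D\phi|^2+\frac{\mu|\phi|^2}{(\mu+|x|)^3}\Big)G\,dx,$$
$$\cQ(\phi_1,\phi_2)=\int\big(\langle D\phi_1,D\phi_2\rangle+\sigma B\langle\phi_1,\phi_2\rangle\big)G\,dx .$$
Equation \eqref{eqw}, and Lemma \ref{coercive} with $r=\sqrt\sigma$, become
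\be\label{weak}
(D_sw,\phi)_G=-\cQ(w,\phi),\qquad\cQ(\phi,\phi)\geq c_0\|\phi\|_\cH^2-C\sigma^{1/2}\|\phi\|^2 .
\ee
By \eqref{estgrad}, $|\nabla_xu|\lesssim\mu(\mu+|x|)^{-2}+k$ with $\|k\|_{L^4(dx)}\lesssim\sigma^{1/4}$. By \eqref{gauss},
\be\label{estk}
\|(1+|x|)\phi\|+\sigma^{-1/4}\|k\phi\|\lesssim\|\phi\|+\|\phi\|_\cH .
\ee
For $|x|\geq M_0\mu$, the unit section $\mathbf e=\pa_\zeta/|\pa_\zeta|$ is well defined. Each of its covariant derivatives is bounded by a constant times the corresponding derivative of $u$. We introduce
$$\psi=\frac1L\log_+\frac{|x|}{M_0\mu},\qquad\Psi=\psi\mathbf e,$$
and decompose
\be\label{decompw}
w=c(s)\Psi+\e,\qquad(\e,\Psi)_G=0,\qquad\gamma(s)=-4s\,c(s)\in\CC .
\ee

\begin{proposition}[Control of the radiation]\label{radiation}
Let $A=|\gamma(s_0)|+s_0^2\|\e(s_0)\|$. For all $s\leq s'$ in $I$,
\be\label{estrad}
\int_{I\cap[s,s+1]}\|\e\|_\cH^2\lesssim\frac{A^2}{s^4},\qquad|\gamma(s')-\gamma(s)|\lesssim\frac A{\sqrt s}.
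\ee
\end{proposition}

\begin{proof}
\step{1}{$\Psi$ is an approximate eigenfunction.}
On its support, $\psi=1+L^{-1}\log(|x|/M_0)$. Hence
\be\label{estpsi}
\|\psi-1\|\lesssim s^{-1},\qquad\|\psi_s\|\lesssim s^{-2},\qquad\|\Psi\|_\cH\lesssim s^{-1/2}.
\ee
We claim that for every $\phi$,
\be\label{eigen}
\cQ(\Psi,\phi)=\frac1s(\Psi,\phi)_G+O\big(s^{-1}\|\phi\|_\cH+s^{-3/2}\|\phi\|\big),
\ee
\be\label{dspsi}
|(D_s\Psi,\phi)_G|\lesssim s^{-2}\|\phi\|+\sigma^{1/4}(1+\|w\|_\cH)(\|\phi\|+\|\phi\|_\cH).
\ee
Write $\phi=\phi_1\mathbf e$ for $|x|\geq M_0\mu$. Then $\cQ(\Psi,\phi)$ differs from $\int\nabla\psi\cdot\nabla\bar\phi_1\,G$ by at most
$$C\int\big(|\nabla\psi||\nabla_xu||\phi|+\psi|\nabla_xu||D\phi|+\psi|\nabla_xu|^2|\phi|\big)G\lesssim L^{-1}\|\phi\|_\cH+\sigma^{1/4}(\|\phi\|+\|\phi\|_\cH).$$
Here we used Cauchy--Schwarz in the variable $y$ for the terms coming from $\mu|x|^{-2}$, and \eqref{estk} for those coming from $k$. Since $\psi$ is harmonic on its support,
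$$\int\nabla\psi\cdot\nabla\bar\phi_1\,G=\frac1{2L}\int_{|x|\geq M_0\mu}\bar\phi_1G-\frac1L\int_0^{2\pi}(\bar\phi_1G)(M_0\mu e^{i\theta})\,d\theta .$$
The last integral is $O(\|\phi\|_\cH)$ by \eqref{hardy}. Now \eqref{eigen} follows from \eqref{estpsi} and $2L=s+4\log s$.

For \eqref{dspsi}, we use $|D_s\Psi|\lesssim|\psi_s|+\psi|\pa_su|$ and $\psi\lesssim1+|x|$, together with \eqref{estk} and
$$\|\pa_su\|\lesssim\sigma^{1/2}\|Dw\|+\||x|\nabla_xu\|\lesssim\sigma^{1/4}(1+\|w\|_\cH).$$

\step{2}{Spectral gap.}
Let $\e_1=(1-\chi_{M_0\mu})\langle\e,\mathbf e\rangle$, a complex valued function. We have
$$\|\nabla\e_1\|\lesssim\|\e\|_\cH+\sigma^{1/4}\|\e\|,\qquad\|\e\|\lesssim\|\e_1\|+\mu\|\e\|_\cH .$$
The orthogonality in \eqref{decompw} and \eqref{estpsi} give $|\int\e_1G|\lesssim s^{-1}\|\e\|$. The Gaussian Poincar\'e inequality for $\e_1$ therefore implies
\be\label{gap}
\|\e\|\lesssim\|\e\|_\cH .
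\ee

\step{3}{Differential inequalities.}
Note that $|c|+\|\e\|\lesssim1$ by \eqref{T2}, and that $\|w\|_\cH\lesssim s^{-1/2}|c|+\|\e\|_\cH$. From \eqref{weak} and \eqref{decompw},
$$\frac12\frac d{ds}\|\e\|^2=-\cQ(\e,\e)-\re\big[c\,\cQ(\Psi,\e)+c\,(D_s\Psi,\e)_G\big].$$
Inserting \eqref{eigen}, \eqref{dspsi} and \eqref{gap}, we obtain
\be\label{lyap}
\frac d{ds}\|\e\|^2+c_0\|\e\|_\cH^2\lesssim\frac{|c|^2}{s^2}.
\ee
Next, $p=(w,\Psi)_G=c\|\Psi\|^2$ satisfies $p_s=-\cQ(w,\Psi)+(w,D_s\Psi)_G$. Taking $\phi=w$ in \eqref{eigen} and \eqref{dspsi} gives
\be\label{eqp}
|(sp)_s|\lesssim s^{-1/2}|c|+\|\e\|_\cH+\|\e\|_\cH^2 .
\ee

\step{4}{Integration.}
We may assume that $I$ is compact. Let $\Gamma=A+\sup_I|\gamma|$. By \eqref{lyap}, \eqref{gap} and Gronwall's lemma,
$$\|\e(s)\|^2+\int_{I\cap[s,s+1]}\|\e\|^2_\cH\lesssim\min\{1,\Gamma^2s^{-4}\}.$$
The integral of the right hand side of \eqref{eqp} over $I\cap[s,s+1]$ is thus $O(\Gamma s^{-3/2})$. Since $\gamma=-4sp\,(1+O(s^{-1}))$, we get $|\gamma(s')-\gamma(s)|\lesssim\Gamma s^{-1/2}$. For large $s_0$ this implies $\Gamma\lesssim A$, and \eqref{estrad} follows.
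\end{proof}

\subsection{Modulation equations}

For $Q\in\Rat_d$, let $V_Q$ be the unique element of $T_Q$ such that
$$m(V_Q)=1,\qquad(V_Q,V)=0\ \mbox{ for all }V\in T_Q^0.$$
It depends smoothly on $Q$. For $\gamma\in\CC$ we define a vector field on $\Rat_d$ by
\be\label{defF}
\cF_\gamma(Q)=-\Lambda Q-\gamma V_Q .
\ee

\begin{proposition}[Modulation equations]\label{modulation}
We have $\beta_s=\beta/8+O(\sigma^{1/8})$. Assume $A\leq A_0$. For every $\delta>0$ there is $s_\delta$, depending only on $(\delta,g,\cC,\Theta,A_0)$, such that for $s,s'\in I$ with $s_\delta\leq s\leq s'\leq s+1$,
\be\label{modeq}
\Big|a(s')-a(s)-\int_s^{s'}\cF_{\gamma(\tau)}(Q_{a(\tau)})\,d\tau\Big|\leq\delta .
\ee
\end{proposition}

\begin{proof}
The law for $\beta$ follows from \eqref{estq}. We now work in the variables $(s,y)$, with $Q=Q_a$. Let $M$ be large, and let $s$ be large depending on $M$. Implicit constants may depend on $A_0$, but do not depend on $M$ unless this is indicated. With $W=4s^2w$, the flow reads
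\be\label{eqU}
U_s+\Big(1+\frac2s\Big)y\cdot\nabla U=D_yW,\qquad D_y=\tfrac12(D_{y_1}-iD_{y_2}).
\ee
By \eqref{decompw},
$$W=-\frac{s\gamma}L\log_+\frac{|y|}{M_0}\,\mathbf e+4s^2\e .$$
Let $n=1+s^2\|\e\|_\cH$, so that $\int_s^{s'}n\lesssim1$ by \eqref{estrad}. From \eqref{eqU}, \eqref{local} and \eqref{roughmod},
\be\label{rough}
\|W\|_{H^1(|y|\leq2M)}+\|U_s\|_{L^2(|y|\leq2M)}+|a_s|\leq C(M)n .
\ee
Since $s/L\to2$, the Hardy bound \eqref{hardy} gives
\be\label{circle}
\int_0^{2\pi}\big|W+2\gamma\log M\,\mathbf e\big|(re^{i\theta})\,d\theta\lesssim n\sqrt{\log M}\quad\mbox{for }M\leq r\leq2M .
\ee
Let $(\phi_1,\phi_2)_M=\int\chi_M\langle\phi_1,\phi_2\rangle dy$, and let $\Pi_M$ be the orthogonal projection onto $T_Q\simeq\CC^{2d}$ for this product. We apply $\Pi_M$ to both sides of \eqref{eqU}.

\step{1}{Flux computation.}
Let $V\in T_Q$ have bounded coefficients. We integrate by parts, using $D_{\bar y}V=0$ and \eqref{local}:
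$$(D_yW,V)_M=-\int\pa_y\chi_M\,\langle W,V\rangle\,dy+O\big(C(M)\sigma^{1/8}n\big).$$
On the support of $\pa_y\chi_M=\frac{\bar y}{2|y|}\pa_r\chi_M$ we have $V=m(V)y^{-1}\mathbf e+O(M^{-2})$. Also $\int\bar y^{-1}\pa_y\chi_M\,dy=-\pi$. Hence \eqref{circle} gives
$$(D_yW,V)_M=-2\pi\gamma\,\overline{m(V)}\log M+O\Big(n|m(V)|\sqrt{\log M}+\frac{n\log M}M\Big).$$
On the other hand, by the definition of $V_Q$,
$$(V_Q,V)_M=2\pi\,\overline{m(V)}\log M+O\big(|m(V)|+M^{-1}\big).$$
Consider the basis of $T_Q$ formed by $(2\pi\log M)^{-1/2}V_Q$ and an orthonormal basis of $T^0_Q$. Its Gram matrix for $(\cdot,\cdot)_M$ is close to the identity, with off diagonal entries $O(M^{-1})$. The product of $D_yW+\gamma V_Q$ with the first vector is $O(n)$, and its products with the others are $O(nM^{-1}\log M)$. Therefore, in $\CC^{2d}$,
\be\label{flux}
\Pi_M(D_yW)=-\gamma V_Q+O\Big(\frac n{\sqrt{\log M}}\Big).
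\ee

\step{2}{The left hand side.}
By \eqref{local}, $\Pi_M(y\cdot\nabla U)=\Lambda Q+O(C(M)\sigma^{1/8})$. Differentiating the definition of $\hat\eta$ gives
$$U_s=\pa_sQ_a+D_s\hat\eta+O\big(|\hat\eta|(|a_s|+|U_s|)\big).$$
Since $\Pi_M$ depends smoothly on $a$, \eqref{local} and \eqref{rough} imply
$$\Pi_MU_s=\frac d{ds}\big(a+\Pi_M\hat\eta\big)+O\big(C(M)\sigma^{1/8}n\big),\qquad|\Pi_M\hat\eta|\leq C(M)\sigma^{1/8}.$$
We combine this with \eqref{eqU} and \eqref{flux}, and integrate in time. The left hand side of \eqref{modeq} is at most $C(\log M)^{-1/2}+C(M)s^{-1}$. It remains to choose first $M$ and then $s_\delta$ large.
\end{proof}

\section{Sharp description of the singularity formation}

\subsection{The reduced dynamics}

For $Q\in\Rat_d$, let $m=m(Q)$ and $Z=-\Lambda Q-mV_Q$. Then $Z\in T_Q^0$, and $(Z,V)=-(\Lambda Q,V)$ for all $V\in T^0_Q$. Thus $Z=0$ if and only if $Q$ is balanced. Moreover
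\be\label{reduced}
dm(\cF_\gamma)=m-\gamma,\qquad\cF_1=Z=\tfrac12\nabla K\ \mbox{ on }\Sigma_d,
\ee
by \eqref{dK}, where the gradient is taken for the metric $\re(\cdot,\cdot)$. We set $\xi=(a,\beta)$ and $\mathbf F(\xi)=(\cF_1(Q_a),\beta/8)$.

\begin{lemma}[Isolating block]\label{block}
Under the assumption of Theorem \ref{thmselect}(i) or (ii), there are smooth functions $\cL_\pm$ on an open subset of $\Rat_d\times\CC$ such that:

\noindent{\em (a)} $\cN=\{\cL_+\leq2,\ \cL_-\leq2\}$ is compact and contained in $\{|\beta|\leq1/2\}$;

\noindent{\em (b)} $\pm d\cL_\pm(\mathbf F)>0$ on $\cN\cap\{\cL_\pm\geq1\}$;

\noindent{\em (c)} $\cD=\cN\cap\{\cL_-=0\}$ is a nonempty compact manifold with boundary $\pa\cD=\cD\cap\{\cL_+=2\}$, and $\pa\cD$ is a retract of $\cN\cap\{\cL_+\geq1\}$.

\noindent In case (i), $\cN$ can be taken to be an arbitrarily small neighborhood of $(Q,0)$.
\end{lemma}

\begin{proof}
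In case (i), $\xi_*=(Q,0)$ is a zero of $\mathbf F$. By \eqref{reduced}, the linearization of $\cF_1$ is self adjoint and invertible on $T^0_Q$, and induces the identity on $T_Q/T_Q^0$. So $\xi_*$ is hyperbolic. We split $\xi-\xi_*=\xi_++\xi_-$ into unstable and stable parts, and take $\cL_\pm=\delta^{-2}|\xi_\pm|^2$, with adapted Euclidean norms and $\delta$ small.

In case (ii), we extend $K$ to $\{m\neq0\}$ by $K(Q)=K(Q(m\,\cdot))$. This extension is invariant under complex dilations, and $dK(V)=2|m|^{-2}\re(V,Z)$ for $V\in T_Q^0$. Let
$$\ell=|m-1|^2+(K-\kappa_d)+|\beta|^2 .$$
Since $\cF_1=m^{-1}Z-(1-m^{-1})\Lambda Q$,
$$d\ell(\mathbf F)=2|m-1|^2+2|m|^{-2}\re(m^{-1})\,(Z,Z)+\tfrac14|\beta|^2 .$$
By Lemma \ref{lemmaK} and Sard's theorem, there are $0<\ell_1<\ell_2<\min\{1/4,\kappa_{d-1}-\kappa_d\}$ such that $K-\kappa_d$, restricted to $\Sigma_d$, has no critical value in $[\ell_1,\ell_2]$. Then $\{\ell\leq\ell_2\}$ is compact, and $d\ell(\mathbf F)>0$ on $\{\ell_1\leq\ell\leq\ell_2\}$. We take $\cL_-=0$ and $\cL_+=1+(\ell-\ell_1)/(\ell_2-\ell_1)$. The flow of $\mathbf F$ provides the retraction.
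\end{proof}

\subsection{Closing the bootstrap}

Let $\cC$ be the projection of $\cN$ onto $\Rat_d$, and let $\Theta=1$. Let $s_0$ be large, with corresponding values $t_0,\sigma_0,\la_0$. For $\xi_0=(a_0,\beta_0)\in\cD$, we solve \eqref{flow} with the data
\be\label{data}
u(t_0,z)=Q_{a_0}\Big(\frac z{\la_0}\Big)+\sigma_0^{1/8}\beta_0-\frac{\bar z}{4s_0}\,\chi(z)\Big(1-\chi\big(\sigma_0^{-3/4}z\big)\Big).
\ee
This is a smooth map into $\Sp$, because the last term vanishes near the poles of the first. The first and last terms have zero mean on the circles of radius comparable to $\sqrt{\sigma_0}$. Hence $\xi(s_0)=\xi_0$ exactly.

The section $w(t_0)$ is $O(s_0^{-1})$ and is supported in $\{|z|\leq2\}$. It equals $-(4s_0)^{-1}(1+O(s_0^{-1}))\mathbf e$ for $2\sigma_0^{3/4}\leq|z|\leq1$. By \eqref{estpsi}, $\|w+(4s_0)^{-1}\Psi\|\lesssim s_0^{-2}$ at $s=s_0$. Consequently
\be\label{initial}
\gamma(s_0)=1+O(s_0^{-1}),\qquad A\lesssim1,\qquad E(u(t_0))-d\Area(g)=2\|w(t_0)\|_{L^2}^2\lesssim s_0^{-2}.
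\ee

\begin{proposition}[Improvement of the bootstrap bounds]\label{bootstrap}
If the solution with data \eqref{data} is trapped on $I$, then on $I$
\be\label{improved}
\sup_z\dist\big(u,Q_a(z/\la)\big)+\|w\|_{L^2}+\|w\|_{L^\infty}\lesssim s_0^{-1},\qquad|\gamma-1|\lesssim s_0^{-1/2}.
\ee
\end{proposition}

\begin{proof}
The bound on $\gamma$ follows from \eqref{estrad} and \eqref{initial}, and the bound on $\|w\|_{L^2}$ from monotonicity.

\step{1}{Control of the map.}
For $|z|\leq\la^{1/2}$, \eqref{esteta} and $|b|\lesssim\sigma^{1/8}$ show that the distance in \eqref{improved} is $O(\sigma^{1/8})$. In the region $|z|\geq\la(t)^{1/2}$ we have $|Q_a(z/\la)|\lesssim\la^{1/2}$, and $|u|^2$ is a bounded subsolution of the heat equation by \eqref{convex}. It is $O(s_0^{-2})$ on the parabolic boundary of this region, and hence in the whole region.

\step{2}{Control of $w$ on the bubble.}
Fix a time $t_1$ in the trapped interval. With $C_1$ as in Lemma \ref{coercive}, let
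$$r(t)^2=t_1-t+4C_1^2\la(t_1)^2,\qquad t_0\leq t\leq t_1.$$
Since $\la(t)\leq\la(t_1)+t_1-t$, we have $C_1\la(t)\leq r(t)\leq1$. The Gaussian $G_{r(t)}$ of Appendix \ref{appcoer} solves the backward heat equation. So \eqref{bochner} and Lemma \ref{coercive} give
$$\frac d{dt}\int|w|^2G_{r(t)}\,dz\leq\frac C{r(t)}\int|w|^2G_{r(t)}\,dz .$$
Since $\int dt/r\lesssim1$, the mean of $|w(t_1)|^2$ over $\{|z|\leq3M_0\la(t_1)\}$ is $O(s_0^{-2})$.

By \eqref{bochner} and Kato's inequality, $(\pa_t-\Delta)|w|\leq C|\nabla u|^2|w|$. After parabolic rescaling by $\la(t_1)$, the potential is bounded in $L^\infty_tL^2_y$, by \eqref{estgrad}, and is therefore subcritical. We apply the local $L^2$ to $L^\infty$ estimate for subsolutions \cite[Ch.~III, \S8]{LSU} on the time interval $[t_1-\la(t_1)^2,t_1]$, truncated at $t_0$ if necessary. We obtain $|w|\lesssim s_0^{-1}$ for $|z|\leq M_0\la$.

\step{3}{Control of $w$ outside the bubble.}
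For $|z|\geq M_0\la(t)$, let $F=|w|^2-C_2s_0^{-2}(2\delta_0^2-|u|^2)$. By \eqref{convex},
$$(\pa_t-\Delta)F\leq\frac{|\nabla u|^2}{2\delta_0^2}F .$$
The potential is bounded on compact time intervals. By step 2, $F\leq0$ on the parabolic boundary if $C_2$ is large. The maximum principle gives $F\leq0$, which completes the proof.
\end{proof}

As long as $\xi(s)\in\cN$, the bounds \eqref{T1}--\eqref{T3} thus hold strictly, and \eqref{estgrad} excludes a singularity at finite $s$. Let $s^*(\xi_0)\in[s_0,+\infty]$ be the first time at which $\max\{\cL_+,\cL_-\}(\xi(s))=2$. By continuity, the solution exists and is trapped up to $s^*$, and at $s^*$ if this time is finite.

\subsection{The topological argument}

\begin{lemma}[Existence of a trapped solution]\label{shoot}
For $s_0$ large, there is $\xi_0\in\cD$ such that $s^*(\xi_0)=+\infty$.
\end{lemma}

\begin{proof}
The modulation equations hold only in integrated form, so we replace the usual transversality by a discrete version. Let $\nu>0$ be small, and let $s_0$ be large depending on $\nu$. By Propositions \ref{modulation} and \ref{bootstrap}, for $s\leq s'\leq\min\{s+\nu,s^*\}$,
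$$\cL_\pm(\xi(s'))-\cL_\pm(\xi(s))=(s'-s)\,d\cL_\pm(\mathbf F)(\xi(s))+O(\nu^2).$$
We fix $\nu$ so that, by Lemma \ref{block}(b), the following holds. During a step of length at most $\nu$, $\cL_\pm$ vary by at most $1/4$. Over a full step, $\cL_+$ increases if it starts above $1$, and $\cL_-$ decreases if it starts above $1$. It follows that $\cL_-\leq3/2$ up to $s^*$. It also follows that once $\cL_+$ has exceeded $3/2$, it stays above $1$ up to $s^*$.

Assume that $s^*(\xi_0)<\infty$ for all $\xi_0\in\cD$. Then $\cL_+(\xi(s^*))=2$, and
$$J(\xi_0)=\Big\{s\in[s_0,s^*]:\ \max_{[s_0,s]}\cL_+(\xi)>3/2\Big\}$$
is a nonempty interval on which $\cL_+(\xi)\geq1$. On the open set $\{\cL_+>3/2\}\supset\pa\cD$ we have $s_0\in J(\xi_0)$. For any other $\xi_0$, pick $s<s^*$ in $J(\xi_0)$. By continuous dependence on the data, $s\in J(\xi_0')$ for all $\xi_0'$ in a neighborhood of $\xi_0$, which we take disjoint from $\pa\cD$. A partition of unity now produces a continuous function $\hat s$ on $\cD$, with $\hat s(\xi_0)\in J(\xi_0)$ and $\hat s=s_0$ on $\pa\cD$.

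The map $\xi_0\mapsto\xi(\hat s(\xi_0))$ is continuous from $\cD$ to $\cN\cap\{\cL_+\geq1\}$, and is the identity on $\pa\cD$. By Lemma \ref{block}(c), we obtain a retraction of the compact manifold $\cD$ onto its boundary, which is impossible.
\end{proof}

\subsection{Proof of Theorems \ref{thmmain} and \ref{thmselect}}

\mbox{}

\step{1}{Convergence of the remainder.}
Let $u$ be given by Lemma \ref{shoot}. It is defined and trapped on $[t_0,0)$, with $a(s)\in\cC$. For each $r>0$, \eqref{estgrad} bounds $\nabla u$ in $L^4(|z|\geq r/2)$ up to $t=0$. Hence all derivatives of $u$ are bounded on $\{|z|\geq r\}$, and $u(t)$ converges there uniformly, with its derivatives, to a map $u^*$. The local energy inequality
$$\int_{|z|\geq2R}|\nabla u(t)|^2\leq\int_{|z|\geq R}|\nabla u(t_0)|^2+CR^{-2}$$
shows that this convergence also holds in $\dot H^1(|z|\geq r)$. Near the origin, \eqref{esteta} gives
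$$\|u(t)-Q_{a,b}(z/\la)\|_{(\dot H^1\cap L^\infty)(|z|\leq r)}\lesssim r^{1/2}+\la^{1/2}.$$
Moreover $b\to0$, so $Q_{a,b}-Q_a\to0$ in $\dot H^1\cap L^\infty$. Passing to the limit in \eqref{esteta} and \eqref{estgrad}, we find $\nabla u^*\in L^2\cap L^4$ and $|u^*(z)|\lesssim|z|^{1/2}$. Letting first $t\to0$ and then $r\to0$, we obtain \eqref{conv} with $Q_{a(s)}$ in place of $Q$. The energy is given by \eqref{initial}. This proves Theorem \ref{thmselect}(ii).

\step{2}{Convergence of the bubble.}
Let $Q$ be a nondegenerate critical point. By \eqref{estrad} and \eqref{improved}, $\gamma(s)$ tends to a limit $\gamma_\infty=1+O(s_0^{-1/2})$. By \eqref{modeq} and the Arzel\`a--Ascoli theorem, every limit point of $a(s)$ as $s\to\infty$ lies on a complete orbit of $\cF_{\gamma_\infty}$ contained in $\cC$.

The map $\tilde Q\mapsto\tilde Q(\gamma_\infty\,\cdot)$ conjugates $\cF_{\gamma_\infty}$ to $\cF_1$. The only complete orbit of $\cF_1$ in a small neighborhood of the hyperbolic zero $Q$ is $Q$ itself. Thus, if $\cN$ is small and $s_0$ is large, $Q_{a(s)}\to Q(\cdot/\gamma_\infty)$.

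We now apply \eqref{scaling} with $k=1/\bar\gamma_\infty$. Since $\la(|k|^2t)\sim|k|^2\la(t)$, the bubble of the new solution is
$$Q\Big(\frac{kz}{\gamma_\infty\la(|k|^2t)}\Big)=Q\Big((1+o(1))\frac z{\la(t)}\Big).$$
This proves Theorem \ref{thmselect}(i).

\step{3}{Necessity of the balancing condition.}
Let $u$ and $Q$ be as in Theorem \ref{thmselect}(iii). We take $\cC=\{Q\}$, the corresponding $\delta_1$, and $\Theta$ large. Then \eqref{T1} and \eqref{T2} hold for large $s$, and $Q_a\to Q$, $b\to0$. By \eqref{estq}, $q\to0$ and $|q|\lesssim\sigma^{1/4}$, so \eqref{T3} also holds for large $s$. Hence $u$ is trapped on some $[s_0,\infty)$, with a finite value of $A$. By Proposition \ref{radiation}, $\gamma$ has a limit $\gamma_\infty$. Taking $s'=s+1\to\infty$ in \eqref{modeq} gives $\cF_{\gamma_\infty}(Q)=0$. Thus $\Lambda Q=-\gamma_\infty V_Q$ is orthogonal to $T^0_Q$, and $Q$ is balanced.

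\step{4}{Generic metrics.}
Let $\mathcal G=\bigcap_d\mathcal G_d$. By Proposition \ref{generic}, $\mathcal G$ is residual. By the same proposition and Baire's theorem in $\mathcal E$, it contains functions $1+\phi$ with $\phi\in\mathcal E$ arbitrarily small. For $f\in\mathcal G$ and any $d$, we apply Theorem \ref{thmselect}(i) to the minimizer of $K$ on $\Sigma_d$. This proves Theorem \ref{thmmain}.\qed

\appendix

\section{The Cauchy--Riemann operator}

\begin{lemma}[Estimate for $\pa_{\bar y}$]\label{dbar}
Let $Q\in\cC'$, and let $\eta$ be a smooth bounded section of $Q^*T\Sp$ over $\CC$ which satisfies \eqref{ortho}. Then
$$\|D\eta\|_{L^4}+\|\jy^{-1/2}\eta\|_{L^\infty}\leq C(g,\cC')\|\pa_{\bar y}\eta\|_{L^4}.$$
\end{lemma}

\begin{proof}
Let $F=\pa_{\bar y}\eta$. For $|y|\geq M_0$ we trivialize the bundle by $\pa_\zeta$, and then $D=\nabla+O(\jy^{-2})$. Let
$$\eta_1(y)=\frac{1-\chi_{M_0}(y)}\pi\int_{|y'|\geq M_0}\Big(\frac1{y-y'}+\frac1{y'}\Big)F(y')\,dy' .$$
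By the Calder\'on--Zygmund and Morrey inequalities, $\eta_1$ obeys the required bound. The section $F-\pa_{\bar y}\eta_1$ is supported in $\{|y|\leq2M_0\}$ and has $L^4$ norm $O(\|F\|_{L^4})$. A line bundle of degree $2d>0$ over the sphere has $H^1=0$. So $\pa_{\bar y}\eta_2=F-\pa_{\bar y}\eta_1$ has a solution whose $W^{1,4}$ norm on the sphere is $O(\|F\|_{L^4})$, uniformly for $Q\in\cC'$. Being holomorphic near infinity, $\eta_2$ obeys the required bound as well. Finally $\eta-\eta_1-\eta_2$ is holomorphic on $\CC$ and is $O(\jy^{1/2})$, so it belongs to $H^0(Q)$. By \eqref{ortho}, it is controlled by $\eta_1+\eta_2$.
\end{proof}

\section{Coercivity bounds}\label{appcoer}

We first record two elementary estimates. They hold for sections of any Hermitian bundle, by Kato's inequality $|\nabla|\phi||\leq|D\phi|$. If $\mathsf G>0$ is a radial nonincreasing weight, integration along rays gives, for $R\geq2$,
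\be\label{hardy}
\mathsf G(R)\int_0^{2\pi}|\phi(Re^{i\theta})|^2d\theta\lesssim\log R\,\Big(\int_{|y|\leq R}|D\phi|^2\mathsf G+\int_{|y|\leq2}|\phi|^2\mathsf G\Big).
\ee
Next, let $G_r=(4\pi r^2)^{-1}e^{-|z|^2/4r^2}$ and $F=|\phi|G_r^{1/2}$. An integration by parts and Ladyzhenskaya's inequality give
\be\label{gauss}
\|\nabla F\|_{L^2}^2+\frac{\|zF\|_{L^2}^2}{16r^4}\leq\int|D\phi|^2G_r+\frac{\|F\|^2_{L^2}}{2r^2},\qquad\|F\|_{L^4}^2\lesssim\|F\|_{L^2}\|\nabla F\|_{L^2}.
\ee

We make no assumption on the curvature of $g$, so the potential $B$ has no sign. Coercivity comes instead from the degree of the bundle.

\begin{lemma}[Coercivity with Gaussian weights]\label{coercive}
There are $c_0,C_1>0$ such that, in the trapped regime and for $C_1\la\leq r\leq1$, every section $\phi$ of $u^*T\Sp$ with $\phi,D\phi\in L^2(G_rdz)$ satisfies
$$\int\big(|D\phi|^2+B|\phi|^2\big)G_r\,dz\geq c_0\int\Big(|D\phi|^2+\frac{\la|\phi|^2}{(\la+|z|)^3}\Big)G_r\,dz-\frac Cr\int|\phi|^2G_r\,dz .$$
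\end{lemma}

\begin{proof}
\step{1}{Exact bubbles.}
Let $B_Q=O(\jy^{-4})$ be the curvature term of $Q\in\cC'$. We claim that there is $c>0$ such that for all large $M$, all $Q\in\cC'$ and all sections $\phi$ of $Q^*T\Sp$, with no boundary condition,
\be\label{neumann}
\int_{|y|\leq M}\big(|D\phi|^2+B_Q|\phi|^2\big)\geq c\int_{|y|\leq M}\big(|D\phi|^2+\jy^{-4}|\phi|^2\big).
\ee
If not, there are $M_n\to\infty$, $Q_n\to Q$ and $\phi_n$ for which the right integral equals $1$ and the left one is at most $1/n$. Along a subsequence, $\phi_n\rightharpoonup\phi$ in $H^1_{loc}$. By \eqref{hardy} with $\mathsf G=1$ and Rellich's theorem, the two potential terms converge to those of $\phi$. By conformal invariance, $\phi$ is an $H^1$ section over the sphere. Thus
$$4\int|D_y\phi|^2=\int\big(|D\phi|^2+B_Q|\phi|^2\big)\leq0 .$$
This means that $\langle\cdot,\phi\rangle$ is a holomorphic section of the dual bundle, which has degree $-2d<0$. So $\phi=0$. The potential terms then tend to $0$, and the left integral tends to $1$, a contradiction.

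\step{2}{Perturbation.}
We use the variable $y$ and the weight $\mathsf G(y)=G_r(\la y)$. By \eqref{hardy},
\be\label{tail}
\int\jy^{-3}|\phi|^2\mathsf G\lesssim\int|D\phi|^2\mathsf G+\int_{|y|\leq2}|\phi|^2\mathsf G .
\ee
Fix a large $M$. If $s_0$ and $C_1$ are large depending on $M$, then $\mathsf G/\mathsf G(0)$ is as close to $1$ as we wish on $\{|y|\leq M\}$. By \eqref{local} and the embedding $H^1\subset L^4$ on this disc, \eqref{neumann} then remains true with the connection and curvature of $U$, the weight $\mathsf G$, and the constant $c/2$.

For $|y|\geq M$, \eqref{estgrad} gives $\la^2|B|\lesssim M^{-1}\jy^{-3}+\la^2h^2$. Since $c$ does not depend on $M$, the first term is absorbed using \eqref{tail} when $M$ is large. For the second we return to the variable $z$. By \eqref{gauss}, for any $\delta>0$,
$$\int h^2|\phi|^2G_r\,dz\lesssim\|F\|_{L^2}\|\nabla F\|_{L^2}\leq\delta\int|D\phi|^2G_r\,dz+\frac{C(\delta)}r\int|\phi|^2G_r\,dz .$$
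We choose $\delta$ small. A last use of \eqref{tail} recovers the weight in the statement.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BHK} J.B. van den Berg, J. Hulshof, J.R. King, Formal asymptotics of bubbling in the harmonic map heat flow, SIAM J. Appl. Math. 63 (2003).

\bibitem{CDY} K.-C. Chang, W.-Y. Ding, R. Ye, Finite-time blow-up of the heat flow of harmonic maps from surfaces, J. Differential Geom. 36 (1992).

\bibitem{DPW} J. D\'avila, M. del Pino, J. Wei, Singularity formation for the two-dimensional harmonic map flow into $S^2$, Invent. Math. 219 (2020).

\bibitem{DT} W. Ding, G. Tian, Energy identity for a class of approximate harmonic maps from surfaces, Comm. Anal. Geom. 3 (1995).

\bibitem{GGT} M. Guan, S. Gustafson, T.-P. Tsai, Global existence and blow-up for harmonic map heat flow, J. Differential Equations 246 (2009).

\bibitem{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\RR^2$, Comm. Math. Phys. 300 (2010).

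\bibitem{HLS} Y. He, Z. Li, C. Song, Refined analysis on finite-time singularities of almost-holomorphic harmonic map flow, arXiv:2610.34132.

\bibitem{JLS} J. Jendrej, A. Lawrie, W. Schlag, Continuous in time bubble decomposition for the harmonic map heat flow, arXiv:2304.05927.

\bibitem{JK} U. Jeong, T. Kim, Classification for the $2$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension $6$, arXiv:2609.27683.

\bibitem{KM} K. Kim, F. Merle, On classification of global dynamics for energy-critical equivariant harmonic map heat flow and radial nonlinear heat equation, Comm. Pure Appl. Math. (2025).

\bibitem{Kim} T. Kim, No bubble trees for the $1$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in low dimensions, arXiv:2608.22447.

\bibitem{LSU} O.A. Ladyzhenskaya, V.A. Solonnikov, N.N. Ural'tseva, Linear and quasilinear equations of parabolic type, Amer. Math. Soc., 1968.

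\bibitem{MZ} F. Merle, H. Zaag, Stability of the blow-up profile for equations of the type $u_t=\Delta u+|u|^{p-1}u$, Duke Math. J. 86 (1997).

\bibitem{QT} J. Qing, G. Tian, Bubbling of the heat flows for harmonic maps from surfaces, Comm. Pure Appl. Math. 50 (1997).

\bibitem{RS1} P. Rapha\"el, R. Schweyer, Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow, Comm. Pure Appl. Math. 66 (2013).

\bibitem{RS2} P. Rapha\"el, R. Schweyer, Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow, Anal. PDE 7 (2014).

\bibitem{Ruback} P.J. Ruback, $\sigma$-model solitons and their moduli space metrics, Comm. Math. Phys. 116 (1988).

\bibitem{RWW} M. Rupflin, A. Waldron, S. Woodward, Topping's conjecture for solutions of harmonic map flow with isolated bubbles, arXiv:2610.13746.

\bibitem{Sam} D. Samuelian, Nonexistence of finite-time blow-up for the equivariant harmonic map heat flow from $B^2$ to $S^2$, arXiv:2606.24555.

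\bibitem{SW} C. Song, A. Waldron, Harmonic map flow for almost-holomorphic maps, 2024.

\bibitem{Struwe} M. Struwe, On the evolution of harmonic mappings of Riemannian surfaces, Comment. Math. Helv. 60 (1985).

\bibitem{Top} P. Topping, Rigidity in the harmonic map heat flow, J. Differential Geom. 45 (1997).

\bibitem{Ward} R.S. Ward, Slowly-moving lumps in the $\CC P^1$ model in $(2+1)$ dimensions, Phys. Lett. B 158 (1985).

\end{thebibliography}

\end{document}
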